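# Class numbers and partitions modulo ℓ beyond the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, modulo an odd prime, a holomorphic modular form of half-integral weight either is supported on finitely many square classes or has $\gg X^{2/3}/\log X$ nonzero coefficients up to $X$. This raises the exponent from $1/2$ to $2/3$ for Hurwitz class numbers and for the partition function modulo every prime $\ell\ge5$. We also remove all hypotheses from Wiles's theorem on class numbers prime to $\ell$ with prescribed splitting, over every totally real field. As a consequence, we classify all Ramanujan-type congruences for Hurwitz class numbers modulo powers of primes $\ell\ge5$.

## 1. Introduction

### Previous results

Let $\ell\ge5$ be prime. Write $h_K$ and $d_K$ for the class number and discriminant of $K$, $H(n)$ for the Hurwitz class number, and $p(n)$ for the partition function.

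**Counting.** Hartung [Ha] proved that $\ell\nmid h_K$ for infinitely many imaginary quadratic fields $K$. Kohnen and Ono [KO] found $\gg\sqrt X/\log X$ such fields with $|d_K|\le X$. Bellaïche, Green and Soundararajan [BGS] proved that a half-integral weight form that is nonconstant modulo $\ell$ has $\gg\sqrt X/\log\log X$ nonzero coefficients up to $X$. Their bound also applies to $p(n)$.

To my knowledge, no exponent above $1/2$ was known in these problems for $\ell\ge5$. For the parity of $p(n)$, Wang [Wa] recently obtained $X^{3/4-o(1)}$ using identities special to characteristic $2$.

**Local conditions.** Following Bruinier [Bru], Wiles [Wi] found a field $K$ with $\ell\nmid h_K$ and prescribed splitting at finitely many odd primes. His theorem excludes:

- split primes $\equiv-1\pmod\ell$;
- ramified primes $\equiv1\pmod\ell$;
- inert primes that are both $\equiv1\pmod\ell$ and $\equiv3\pmod4$.

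Beckwith [Be] obtained the Kohnen–Ono count under these hypotheses. Beckwith, Raum and Richter [BRR] removed the first restriction when all the prescribed primes split. They suggested that every Ramanujan-type congruence for $H(n)$ comes from the class number formula, and proved this for the "non-holomorphic" congruences. Over other totally real fields, the results of Takai and Hoàng need hypotheses on $\ell$ or on the field, or a computed witness; see [Ho].

### New results

Fix a place $\lambda$ of $\overline{\mathbb Q}$ above $\ell$. Integrality and congruences of Fourier coefficients refer to $\lambda$. Implied constants may depend on everything except $X$, and $X$ is large.

**Theorem 1.** *Let $\ell$ be an odd prime. Let $f=\sum a(n)q^n$ be a holomorphic modular form of weight $k\in\frac12+\mathbb Z$ on $\Gamma_1(N)$, where $4\mid N$, with algebraic $\lambda$-integral coefficients. Put $\mathcal A=\{n\ge1:a(n)\not\equiv0\}$, and let $\mathcal T$ be the set of squarefree parts of elements of $\mathcal A$. If some element of $\mathcal T$ does not divide $N\ell$, then*

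$$\#\{n\in\mathcal A:n\le X\}\gg\frac{X^{2/3}}{\log X}.\tag{1}$$

*Moreover,*

$$\sum_{t\in\mathcal T,\ t\le X}t^{-1/2}\gg\frac{X^{1/6}}{\log X},\qquad \#\{t\in\mathcal T:t\le X\}\gg\frac{\sqrt X}{\log X}.\tag{2}$$

The hypothesis is necessary, since without it the count in (1) is $O(\sqrt X)$. The last bound in (2) is of Kohnen–Ono type and is included for the applications.

**Corollary 2.** *For every prime $\ell\ge5$,*

$$\#\{n\le X:\ell\nmid p(n)\}\gg X^{2/3}/\log X.$$

**Theorem 3.** *Let $F$ be a totally real field, $\ell$ an odd prime, and $S$ a finite set of finite places of $F$. For each $v\in S$, let $A_v$ be a quadratic étale $F_v$-algebra. Then infinitely many CM quadratic extensions $K/F$ satisfy $K\otimes F_v\cong A_v$ for all $v\in S$ and $\ell\nmid h_K/h_F$.*

**Corollary 4.** *Let $\ell\ge5$ and fix any such local conditions over $\mathbb Q$. Let $\mathcal K$ be the set of imaginary quadratic fields that satisfy them and have $\ell\nmid h_K$. Put $D(X)=\#\{K\in\mathcal K:|d_K|\le X\}$.*

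1. *There are $\gg X^{2/3}/\log X$ integers $n\le X$ with $\ell\nmid H(n)$ and $\mathbb Q(\sqrt{-n})\in\mathcal K$.*
2. *We have $\sum_{K\in\mathcal K,\,|d_K|\le X}|d_K|^{-1/2}\gg X^{1/6}/\log X$.*
3. *Every interval $[X^{1/4},X]$ contains a $Y$ with $D(Y)\gg Y^{2/3}/\log Y$.*
4. *We have $D(X)\gg\sqrt X/\log X$.*

Parts 1–3 are new even without local conditions. For comparison, the Kohnen–Ono bound gives only $\log\log X$ in part 2. For the unweighted count of fields, the exponent $2/3$ is proved at the scales in part 3, not at every $X$.

For $0\ne x\in\mathbb Z_p$, let $d$ be the discriminant of the maximal order of $\mathbb Q_p[y]/(y^2+x)$. Let $\chi=1,-1,0$ according as this algebra is split, an unramified field, or ramified. Write $-x=du^2$ and $e=v_p(u)$. Put

$$\sigma_p(x)=1+(p-\chi)\frac{p^e-1}{p-1}\quad(e\ge0),\qquad\sigma_p(x)=0\quad(e<0).$$

If $K=\mathbb Q(\sqrt{-n})$ has $w_K$ roots of unity, the Hurwitz class number formula reads

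$$H(n)=\frac{2h_K}{w_K}\prod_p\sigma_p(n).\tag{3}$$

**Corollary 5.** *For $\ell\ge5$, $a\ge1$ and $b\in\mathbb Z$,*

$$\min_{0<n\equiv b\ (a)}v_\ell(H(n))=\sum_{p\mid a}\ \min_{0\ne x\in b+a\mathbb Z_p}v_\ell(\sigma_p(x)).$$

Thus every congruence $H(an+b)\equiv0\pmod{\ell^m}$ is forced by the local factors in (3), as predicted in [BRR] for $m=1$.

### Method

Bringmann and Kane [BK] use the operators $U_p$, $V_p$ and sieving to residue classes to turn class numbers into holomorphic modular forms of controlled level. They then apply the valence formula to prove identities. We use the same mechanism modulo $\ell$ to prove nonvanishing.

The level in their sieving lemma is a least common multiple, so applying $U_p$ and then sieving modulo the *same* prime $p$ costs level $p^2$ rather than $p^3$. We multiply the sieved pieces together and apply the valence formula once. This produces $\gg p$ nonzero coefficients at multiples of $p$ of size $O(p^3)$.

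Theorem 3 supplies the initial nonvanishing under arbitrary local conditions. Like [Wi], its proof uses a trace formula. We localize that formula at an eigenform that is alone in its congruence class, constructed by Ramakrishna's method [Ram, Ta, Kh].

## 2. Proof of Theorem 1

Put $\Gamma=\Gamma_1(N)$, $\mu=[\mathrm{SL}_2(\mathbb Z):\Gamma]$, $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\theta=\sum_{n\in\mathbb Z}q^{n^2}$. The group $\Gamma$ acts on the right by

$$(\Phi|\gamma)(\tau)=\bigl(\theta(\tau)/\theta(\gamma\tau)\bigr)^{2k}\Phi(\gamma\tau).$$

For a prime $p\nmid N$, it surjects onto $\mathrm{SL}_2(\mathbb F_p)$. Let $\Gamma^0(p)$ be the group of matrices that are lower triangular modulo $p$. As usual, $f|U_p=\sum a(pn)q^n$ and $f|V_p=f(p\tau)$. We use three standard facts.

**(F1) Operators** ([Sh, §1], [BK, Lemma 2.3]). Restricting the expansion of $f$ to a residue class modulo $M$ gives a form on $\Gamma_1(NM^2)$. For $p\nmid N$, the forms $f|U_p$, $f|V_p$ and $\theta(p\tau)^{2k}$ transform under $\Gamma\cap\Gamma_0(p)$ with the character $(\frac dp)$, where $d$ is the lower right entry. If $p\equiv1\pmod N$, then $f|T(p^2)$ is a form on $\Gamma$ with $n$-th coefficient

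$$a(p^2n)+\left(\tfrac np\right)p^{k-3/2}a(n)+p^{2k-2}a(n/p^2).$$

**(F2) The valence formula modulo $\lambda$** [St]. Consider an integral form of weight $w$ on a congruence subgroup of index $\iota$ containing $T$. If it is nonzero modulo $\lambda$, it has a nonzero coefficient modulo $\lambda$ at some $n\le w\iota/12$. Taking fourth powers covers half-integral weights and quadratic characters.

**(F3) The $q$-expansion principle** [DR, VII.3.12]. Let $p\nmid N\ell$ be prime. On forms for $\Gamma\cap\Gamma(p)$ with algebraic coefficients, the action of $\Gamma$ preserves integrality and congruences modulo $\lambda$. The cited result gives this in integral weight for all $\gamma\in\Gamma_0(\ell^a)$, where $\ell^a$ exactly divides the level. Multiplying by $\theta$, a unit in $\mathbb Z[[q]]$, gives our case. Its use for sieved series follows Radu [Rad].

Divide $f|U_p$ and $f$ by $\theta(p\tau)^{2k}$, and replace $\tau$ by $\tau/p$. Then (F1) gives, for $p\nmid N$ and $\gamma\in\Gamma\cap\Gamma^0(p)$,

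$$(f|U_p)(\tau/p)\ \text{is fixed by }\gamma,\qquad f(\tau/p)\ \text{is multiplied by }\left(\tfrac dp\right).\tag{4}$$

**Lemma 6.** *If $\mathcal T$ is finite, then all its elements divide $N\ell$.*

*Proof.* Suppose that a prime $r\nmid N\ell$ divides the squarefree part $t$ of some $n_1\in\mathcal A$. For each $t'\in\mathcal T\setminus\{t\}$, choose a prime $s\nmid2n_1t'$ with $(\frac{tt'}s)=-1$, and restrict $f$ to $n\equiv n_1\pmod s$. This keeps $n_1$, removes the square class of $t'$, and leaves the level prime to $r$. After enlarging $N$, we may therefore assume that $f$ modulo $\lambda$ is a nonzero series in $q^r$.

The reduction of $f(\tau/r)$ is then fixed by $T$. By (4), it is also fixed by the elements of $\Gamma$ that are lower unipotent modulo $r$. These elements and $T$ generate $\Gamma$, so by (F3) the reduction is fixed by $\Gamma$. But by (4), some element that is diagonal modulo $r$ multiplies it by $-1$. Since $\ell$ is odd, this is a contradiction. ∎

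So $\mathcal T$ is infinite under the hypothesis of Theorem 1. Fix an integer $C\ge k\mu/6$ and put $R=8N\ell\cdot C!$. Choose $n_1\in\mathcal A$ whose squarefree part has a prime factor not dividing $R$. Let

$$\mathcal P=\left\{p\text{ prime}:p\equiv1\ (\mathrm{mod}\ R),\ \left(\tfrac{n_1}p\right)=-1\right\}.$$

By quadratic reciprocity, $\mathcal P$ contains all primes in some reduced residue class. Hence it has $\gg Y/\log Y$ elements in $(Y/2,Y]$. For $p\in\mathcal P$ we have $p>C$, and $(\frac jp)=1$ for $1\le j\le C$.

The next lemma is a version of the Kohnen–Ono argument.

**Lemma 7.** *For each $p\in\mathcal P$ there is an $n\le Cp$ with $p\nmid n$ and $pn\in\mathcal A$.*

*Proof.* Consider

$$\Psi=f|U_p-\bigl(f|T(p^2)-f\bigr)|V_p.$$

It is an integral form on $\Gamma\cap\Gamma_0(p)$ with quadratic character. For $p\nmid n$, its $n$-th coefficient is $a(pn)$. Since $p\equiv1\pmod\ell$, its $pj$-th coefficient is congruent to

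$$\left(1-\left(\tfrac jp\right)\right)a(j)-a(j/p^2).$$

This vanishes for $0\le j\le C$, and it equals $2a(n_1)\not\equiv0$ for $j=n_1$. So $\Psi\not\equiv0$. By (F2), it has a nonzero coefficient at some $n\le k\mu(p+1)/12\le Cp$, and this $n$ cannot be a multiple of $p$. ∎

The main step multiplies this one coefficient into many.

**Proposition 8.** *For each $p\in\mathcal P$, at least $(p-1)/4$ multiples of $p$ in $[1,2Cp^3]$ belong to $\mathcal A$.*

*Proof.* Put $G(\tau)=(f|U_p)(\tau/p)$ and $\zeta=e^{2\pi i/p}$. For $m\in\mathbb F_p^\times$, define

$$G_m=\sum_{n\equiv m\ (p)}a(pn)q^{n/p}=\frac1p\sum_{j\bmod p}\zeta^{-jm}\,G|T^j.$$

By (4), $G$ is fixed by the normal subgroup $\Gamma\cap\Gamma(p)$ of $\Gamma$. Hence so is each $G_m$.

Let $\gamma\in\Gamma$ be congruent to $\mathrm{diag}(u,u^{-1})$ modulo $p$. Then $G|\gamma=G$ by (4), and $T^j\gamma\equiv\gamma T^{j/u^2}\pmod p$. Therefore

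$$G_m|\gamma=G_{mu^2},\qquad G_m|T=\zeta^mG_m.\tag{5}$$

By Lemma 7, some $G_{m_0}$ is nonzero modulo $\lambda$. By (5) and (F3), the same holds for every $G_m$ with $m$ in the coset $\mathcal C=m_0(\mathbb F_p^\times)^2$. Put

$$P=\prod_{m\in\mathcal C}G_m.$$

This form has weight $k(p-1)/2$, which is an even integer because $p\equiv1\pmod8$. Elements of $\Gamma$ that are diagonal modulo $p$ permute its factors. The matrix $T$ fixes it, because $\sum_{m\in\mathcal C}m=0$ in $\mathbb F_p$. So $P$ is a modular form on $\Gamma\cap\Gamma_0(p)$, a group of index $\mu(p+1)$.

Let $n(m)$ be the least $n\equiv m\pmod p$ with $pn\in\mathcal A$. Modulo $\lambda$, the product $P$ is nonzero and has order $\sum_m n(m)/p$. By (F2),

$$\sum_{m\in\mathcal C}\frac{n(m)}p\le\frac{p-1}2\cdot\frac{k\mu(p+1)}{12}.$$

The average of the $n(m)$ is thus at most $Cp^2$. At least half of them are at most $2Cp^2$, and they are distinct because they are distinct modulo $p$. ∎

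*Proof of Theorem 1.* Put $Y=(X/2C)^{1/3}$ and apply Proposition 8 to all $p\in\mathcal P\cap(Y/2,Y]$. We obtain $\gg Y^2/\log Y$ pairs $(p,n)$ with $p\mid n$, $n\in\mathcal A$ and $n\le X$. An integer $n\le X$ has at most three prime factors exceeding $Y/2$. This proves (1).

Each $t\in\mathcal T$ accounts for at most $\sqrt{X/t}$ elements of $\mathcal A\cap[1,X]$. So (1) gives the first bound in (2).

For the second bound, put $Y=\sqrt{X/C}$. By Lemma 7, each $p\in\mathcal P\cap(Y/2,Y]$ divides some $t\in\mathcal T$ with $t\le X$. Each such $t$ has at most two of these prime factors. ∎

## 3. Proofs of the corollaries

**Corollary 2.** Choose $\beta$ with $(\frac{1-24\beta}\ell)=-1$. By the construction of Ahlgren and Ono [AO], followed by sieving modulo $\ell$, the series

$$\sum_{n\equiv\beta\ (\ell)}p(n)q^{24n-1}$$

is congruent modulo $\ell$ to a holomorphic form of half-integral weight with integer coefficients. Its level $N$ has no prime factors other than $2$, $3$ and $\ell$.

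This series is nonzero modulo $\ell$. Indeed, by [AB] the only congruences $p(\ell n+\beta)\equiv0\pmod\ell$ are Ramanujan's three, and those have $24\beta\equiv1\pmod\ell$.

Every exponent in the series is prime to $6\ell$ and is $\equiv2\pmod3$. Its squarefree part is therefore greater than $1$ and prime to $N\ell$. Theorem 1 applies. ∎

**Corollary 4.** We may add the condition that a new odd prime $r$ is inert. Choose $K_0\in\mathcal K$ by Theorem 3. Let $\mathcal N$ be the set of integers $n$ with $-n/d_{K_0}\in(\mathbb Z_s^\times)^2$ for all $s\in S$. It is a union of residue classes, and it contains $|d_K|$ for every $K\in\mathcal K$.

By Zagier [Za], the series $\sum H(n)q^n$ has a modular completion of weight $3/2$ and moderate growth. Its non-holomorphic part is supported on the exponents $-m^2$. None of these lies in $\mathcal N$, because $r$ is inert. By [BK, Lemma 2.3],

$$f=\sum_{n\in\mathcal N,\ n>0}H(n)q^n$$

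is therefore a holomorphic modular form.

For this $f$, the set $\mathcal T$ is infinite by Theorem 3. By (3), every $n\in\mathcal A$ has $\mathbb Q(\sqrt{-n})\in\mathcal K$. Since $\mathbb Q(\sqrt{-t})$ has discriminant $-t$ or $-4t$, Theorem 1 gives parts 1, 2 and 4.

Suppose that $D(Y)\le cY^{2/3}/\log Y$ throughout $[X^{1/4},X]$. Partial summation then bounds the sum in part 2 by $2X^{1/8}+13cX^{1/6}/\log X$. For small $c$ this contradicts part 2, which proves part 3. ∎

Without local conditions, Theorem 3 is not needed. One can apply Theorem 1 to $\theta^3=\sum(12H(4n)-24H(n))q^n$ (see [BK]), whose coefficient of $q^3$ is $8$.

**Corollary 5.** The inequality $\ge$ follows from (3). For the converse, assume that the right side is finite, and choose a minimizer $x_p$ for each $p\mid a$.

Theorem 3 gives an imaginary quadratic field $K$ with $\ell\nmid h_K$ and $-x_p=d_Ku_p^2$ for all $p\mid a$. Here $u_p\in\mathbb Z_p$, because $\sigma_p(x_p)\ne0$. Put $g=\prod_{p\mid a}p^{v_p(u_p)}$. Choose an integer $u$ prime to $ad_K$ with $u\equiv u_p/g\pmod{a\mathbb Z_p}$ for all $p\mid a$.

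The quadratic character of $K$ is odd. So for one choice of sign, the primes $s\equiv\pm u\pmod{ad_K}$ split in $K$. Take such a prime $s\ne\ell$ and put $n=|d_K|g^2s^2$. Then $n\equiv b\pmod a$, and $\sigma_p(n)=\sigma_p(x_p)$ for $p\mid a$. Also $\sigma_s(n)=s$, and all other local factors are $1$. Now (3) gives equality. ∎

## 4. Proof of Theorem 3

The notation in this section is independent of the preceding ones. Write $G_v$ for a decomposition group, $I_v$ for its inertia group, $\epsilon$ for the cyclotomic character, and $h^i=\dim H^i$.

We use Poitou–Tate duality and the Greenberg–Wiles formula [NSW, Ch. VIII], the Jacquet–Langlands correspondence with multiplicity one, and the following two results.

**(G1)** A cuspidal Hilbert eigenform $\Pi$ of parallel weight $2$ and trivial central character has an $\ell$-adic representation $\rho_\Pi$ with determinant $\epsilon$. This representation satisfies local–global compatibility at all finite places (Carayol, Taylor, Saito, Kisin, Liu and Skinner; see [Sk]). In particular, if $\Pi_v=\mathrm{St}\otimes\eta$, then $\rho_\Pi|_{G_v}\cong\eta\otimes\left(\begin{smallmatrix}\epsilon&*\\0&1\end{smallmatrix}\right)$.

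**(G2)** Let $p$ be odd, and let $\rho:G_F\to\mathrm{GL}_2(\mathbb Q_p)$ be continuous and finitely ramified, with cyclotomic determinant. Suppose it is potentially semistable with Hodge–Tate weights $\{0,1\}$ above $p$. If $\bar\rho$ is modular and is absolutely irreducible on $G_{F(\zeta_p)}$, then $\rho$ comes from such a form $\Pi$. This follows from [BD, Thm. 3.2.2], with the case $p=5$ completed in [FLS]; see [LH, Thm. 2.1].

It suffices to find one field $K$, since finitely many fields can be excluded by adding local conditions. Enlarge $S$ to contain all places above $\ell$. Add also a place that splits completely in $F(\zeta_\ell)$, and take $A_v$ to be a field there. Then no $K$ satisfying the conditions contains $\zeta_\ell$. Fix a finite place $v_0\notin S$ with $v_0\nmid3$.

### 4.1. An elliptic curve

**Lemma 9.** *There is a modular semistable elliptic curve $E/F$ with squarefree discriminant ideal such that:*

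- *its set $\Sigma$ of bad places contains $S\cup\{v_0\}$;*
- *the image of $G_F$ on $E[\ell]$ contains $\mathrm{SL}_2(\mathbb F_\ell)$.*

*Proof.* For $a\in\mathcal O_F$, the curve $y^2+xy=x^3+a$ has $c_4=1$ and $\Delta=-a(1+432a)$, so it is semistable. Let $a$ range over a box of side $Z\to\infty$, and put $g=[F:\mathbb Q]$.

Impose $v(a)=1$ for $v\in S\cup\{v_0\}$, and $v(\Delta)\le1$ elsewhere. The latter condition removes at most two classes modulo $\mathfrak p_v^2$. An ideal $\mathfrak a$ has $O(Z^g/N\mathfrak a)$ nonzero elements of size $O(Z)$. So the places with $Nv>z$ together remove $O(Z^g\sum_{Nv>z}Nv^{-2})$ values of $a$. A positive proportion of the $a$ therefore satisfy all the conditions.

Let $p\in\{3,\ell\}$. The map $a\mapsto j=1/\Delta$ has degree $2$, so it does not factor through $X_0(p)\to X(1)$, which has degree $p+1$. The $a$ giving an $F$-rational $p$-isogeny thus form a thin set, and thin sets have density zero [Se, §13.1]. Choose $a$ outside these sets.

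Then $E[p]$ is irreducible, and $I_{v_0}$ acts on it through a group of order $p$. So the image contains $\mathrm{SL}_2(\mathbb F_p)$. Finally, $E$ is modular by the Langlands–Tunnell theorem and (G2) with $p=3$. ∎

Let $V=E[\ell]$, with Galois action $\bar\rho$. For $v\in\Sigma$, Tate uniformization gives an exact sequence

$$0\to\delta_v\bar\epsilon\to V\to\delta_v\to0,\tag{6}$$

where $\delta_v$ is unramified and $\delta_v^2=1$. Its class is the Kummer class of a uniformizer, so it does not split.

**Lemma 10.** *Let $v\mid\ell$. No characteristic zero lift of $\bar\rho|_{G_v}$ with Hodge–Tate weights $\{0,1\}$ becomes crystalline over a finite tamely ramified extension $L/F_v$.*

*Proof.* Suppose one does, and enlarge $L$ so that $\delta_v$ becomes trivial. By [Br], the lift comes from an $\ell$-divisible group over $\mathcal O_L$. So $V$ has a finite flat model.

Taking schematic closures in (6) gives $0\to\mathcal G_1\to\mathcal G\to\mathcal G_2\to0$. The generic isomorphism $\mathbb Z/\ell\to\mathcal G_2$ extends over $\mathcal O_L$. By Cartier duality, so does $\mathcal G_1\to\mu_\ell$. Pulling back and pushing out, we find that the Kummer class lies in

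$$H^1_{\rm fppf}(\mathcal O_L,\mu_\ell)=\mathcal O_L^\times/(\mathcal O_L^\times)^\ell.$$

But a uniformizer of $F_v$ has valuation prime to $\ell$ in $L$. ∎

### 4.2. A rigid eigenform

Call a finite place $w\notin\Sigma$ *auxiliary* if $\bar\rho(\mathrm{Frob}_w)$ has eigenvalues $-1$ and $1$. Then (6) holds at $w$ with $\delta_w=1$, and it splits. At every bad or auxiliary place,

$$\dim\mathrm{Hom}_{G_v}(V,\delta_v)=1.\tag{7}$$

At such a place, call a lift of $\bar\rho|_{G_v}$ *special* if it has determinant $\epsilon$ and has $\delta_v$ as a free rank one quotient.

Let $W=\mathrm{ad}^0V$, with Tate dual $W^*\cong W(1)$. Let $\mathfrak n_v\cong\mathbb F_\ell(1)$ be the subspace of $W$ killed by composition with $V\to\delta_v$. Let $L_v$ be the image of $H^1(G_v,\mathfrak n_v)$ in $H^1(G_v,W)$. Put $d_v=[F_v:\mathbb Q_\ell]$ if $v\mid\ell$, and $d_v=0$ otherwise.

**Lemma 11.** *Let $v$ be bad or auxiliary.*

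1. *We have $\dim L_v=h^0(G_v,W)+d_v$.*
2. *Every special lift modulo $\ell^n$ extends to a special lift modulo $\ell^{n+1}$.*
3. *Let $\mathcal O$ be the ring of integers of an $\ell$-adic field, with uniformizer $\varpi$ and residue field $\mathbb F$. Let $\rho_1$ be special modulo $\varpi^{n+1}$, where $n\ge1$, and let $c$ be a cocycle in $W\otimes\mathbb F$. Then $(1+\varpi^nc)\rho_1$ is special if and only if $[c]\in L_v\otimes\mathbb F$.*
4. *The space $L_{v_0}$ is the unramified subspace.*

*Proof.* (1) We have $W/\mathfrak n_v\cong\mathrm{Hom}(V,\delta_v)$, so $h^0(W/\mathfrak n_v)=1$ by (7). The long exact sequence gives

$$\dim L_v=h^0(W)+h^1(\mathfrak n_v)-h^0(\mathfrak n_v)-1.$$

The local Euler characteristic formula gives $h^1(\mathfrak n_v)-h^0(\mathfrak n_v)=1+d_v$.

(2) By Kummer theory, $H^1(G_v,\mu_{\ell^{n+1}})\to H^1(G_v,\mu_{\ell^n})$ is onto.

(3) The "if" direction is clear. Conversely, (7) and dévissage show that the surjection onto $\delta_v$ modulo $\varpi^n$ is unique up to a unit. After changing $c$ by a coboundary, the two lifts therefore have the same surjection modulo $\varpi^{n+1}$. Then $c$ takes values in $\mathfrak n_v\otimes\mathbb F$.

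(4) The group $I_{v_0}$ acts by $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, where $b$ spans $\mathrm{Hom}(I_{v_0},\mathbb F_\ell)$. On $I_{v_0}$, any $\mathfrak n_{v_0}$-valued cocycle is thus a multiple of the coboundary of $\mathrm{diag}(1,-1)$. So $L_{v_0}$ lies in the unramified subspace, and the dimensions agree by part 1. ∎

For a finite set $Q$ of auxiliary places, let $\mathrm{Sel}_Q\subset H^1(F,W)$ consist of the classes that lie in $L_v$ for $v\in\Sigma\cup Q$ and are unramified elsewhere. Let $\mathrm{Sel}_Q^*\subset H^1(F,W^*)$ be the dual Selmer group.

The modules $W$ and $W^*$ are irreducible. They are not isomorphic, since complex conjugation has traces $-1$ and $1$ on them. Each real place has $h^0(G_v,W)=1$, and $\sum d_v=[F:\mathbb Q]$. The Greenberg–Wiles formula therefore gives

$$\dim\mathrm{Sel}_Q=\dim\mathrm{Sel}_Q^*.$$

**Lemma 12.** *There is a set $Q$ with $\mathrm{Sel}_Q=\mathrm{Sel}_Q^*=0$.*

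*Proof.* Suppose that $0\ne\phi\in\mathrm{Sel}_Q$ and $0\ne\psi\in\mathrm{Sel}_Q^*$. We find a place $w$ that lowers the dimension.

Put $M=F(E[\ell])$. By Lemma 11(4), both classes vanish on $I_{v_0}$, whose image in $\mathrm{Gal}(M/F)$ is a Sylow $\ell$-subgroup. So neither class is inflated from $\mathrm{Gal}(M/F)$, and both are nonzero on $G_M$. Since $W$ and $W^*$ are irreducible and non-isomorphic, the map $(\phi,\psi):G_M\to W\oplus W^*$ is onto.

Let $c$ be a complex conjugation, and choose a basis with $\bar\rho(c)=\mathrm{diag}(-1,1)$. Decompose $W=\mathfrak n\oplus\mathfrak t\oplus\mathfrak n^-$ into upper, diagonal and lower parts. Choose $\sigma\in G_Mc$ such that $\phi(\sigma)$ has nonzero $\mathfrak t$-component and $\psi(\sigma)$ has nonzero $\mathfrak n^*$-component. By Chebotarev's theorem, there is an auxiliary place $w\notin Q$ with Frobenius $\sigma$ in the field cut out by $\bar\rho$, $\phi$ and $\psi$.

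The group $G_w$ acts trivially on $\mathfrak t$ and on $\mathfrak n^*$. We have $L_w=H^1(G_w,\mathfrak n)$ and $H^1_{\rm ur}(G_w,W)=H^1_{\rm ur}(G_w,\mathfrak t)$. Hence $\phi_w\notin L_w$ and $\psi_w\notin L_w^\perp$.

Let $\mathrm{Sel}'$ be defined like $\mathrm{Sel}_Q$, but with the two-dimensional condition $L_w\oplus H^1_{\rm ur}$ at $w$. Its dual Selmer group is contained in $\mathrm{Sel}_Q^*$ and omits $\psi$. So

$$\dim\mathrm{Sel}'=1+\dim(\mathrm{Sel}')^*\le\dim\mathrm{Sel}_Q.$$

Thus $\mathrm{Sel}'=\mathrm{Sel}_Q$. Its subgroup $\mathrm{Sel}_{Q\cup\{w\}}$ omits $\phi$, so it is smaller. ∎

Fix such a set $Q$.

**Proposition 13.** *Up to isomorphism over $\overline{\mathbb Q}_\ell$, there is exactly one lift $\rho$ of $\bar\rho$ with determinant $\epsilon$ that is special at $\Sigma\cup Q$ and unramified at all other finite places. It equals $\rho_\Pi$ for an eigenform $\Pi$ with $\Pi_v=\mathrm{St}\otimes\delta_v$ for all $v\in\Sigma\cup Q$.*

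*Proof.* Let $\mathcal G$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma\cup Q\cup\infty$. Since $\mathrm{Sel}_Q^*=0$, Poitou–Tate duality gives an injection and a surjection

$$H^2(\mathcal G,W)\hookrightarrow\bigoplus_{v\in\Sigma\cup Q}H^2(G_v,W),\qquad H^1(\mathcal G,W)\twoheadrightarrow\bigoplus_{v\in\Sigma\cup Q}H^1(G_v,W)/L_v.$$

Take a lift modulo $\ell^n$ of the required kind. By the injection and Lemma 11(2), it lifts modulo $\ell^{n+1}$. By the surjection and Lemma 11(3), this lift can be adjusted to be special. In the limit we obtain $\rho$ over $\mathbb Z_\ell$.

Two lifts of the required kind over $\mathcal O$ that agree modulo $\varpi^n$ differ modulo $\varpi^{n+1}$ by a class in $\mathrm{Sel}_Q\otimes\mathbb F=0$. Uniqueness follows by induction.

Special lifts are semistable above $\ell$, so (G2) gives $\rho=\rho_\Pi$. For $v\in\Sigma\cup Q$, (G1) shows that $\Pi_v$ is either $\mathrm{St}\otimes\delta_v$ or $\delta_v\circ\det$. The second is impossible because $\Pi_v$ is generic. ∎

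### 4.3. A Hecke operator with trace prime to ℓ

Choose algebras $A_v$ for $v\in\Sigma\setminus S$ so that the set

$$\{v\mid\infty\}\ \cup\ Q\ \cup\ \{v\in\Sigma:A_v\text{ is a field}\}$$

has even size. This is possible because $v_0\in\Sigma\setminus S$. Let $B$ be the quaternion algebra ramified exactly at this set, and put $\mathbf G=B^\times/F^\times$. When $A_v$ is a field, embed it in $B_v$, and let $\mathfrak P_v$ be the maximal ideal of the maximal order $\mathcal O_{B_v}$.

For $v\in\Sigma$, choose a compact open subgroup $J_v\subset\mathbf G(F_v)$ and an element $\gamma_v$ as follows.

**(a) $A_v$ is split.** Let $J_v$ be the image of the Iwahori subgroup, and let $\gamma_v=\mathrm{diag}(\varpi_v,1)$.

**(b) $A_v$ is a field and $v\mid\ell$.** Let $J_v$ be the image of $1+\mathfrak P_v$, and let $\gamma_v\in A_v^\times$ have trace zero.

**(c) $A_v$ is a field and $v\nmid\ell$.** Let $\mu_v$ be the group of $\ell$-power roots of unity in $A_v$. Choose $\gamma_v\in A_v^\times\setminus F_v^\times\mu_v$, taking a uniformizer if $A_v$ is ramified. Let $J_v$ be the image of $\mu_v(1+\mathfrak P_v^n)$ for a large $n$.

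In every case,

$$\text{each element of }J_v\gamma_vJ_v\text{ generates an algebra isomorphic to }A_v.\tag{8}$$

In case (a), the element has a representative with unit trace and non-unit determinant, so Hensel's lemma applies. In case (b), the discriminant of $\gamma_vu$ lies in $4\gamma_v^2(1+\mathfrak p_v)$ for $u\in1+\mathfrak P_v$, and $v$ is odd. In case (c), the set $\gamma_v\mu_v$ is finite and consists of generators of $A_v$, and the square class of a nonzero discriminant is locally constant.

Put $J_v=\mathbf G(F_v)$ for $v\in Q$, and $J_v=\mathrm{PGL}_2(\mathcal O_v)$ at the remaining finite places. Let $J=\prod J_v$. The operator

$$\Theta=\prod_{v\in\Sigma}[J_v\gamma_vJ_v]$$

acts on functions on the finite set $\mathbf G(F)\backslash\mathbf G(\mathbb A_f)/J$. This space is $\bigoplus\pi^J$, where $\pi$ runs over the automorphic representations of $\mathbf G$ that are trivial at infinity. The operator $\Theta$ commutes with the Hecke operators $T_w$ for $w\notin\Sigma\cup Q$.

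**Lemma 14.** *Among the $\pi$ whose $T_w$-eigenvalues are congruent to those of $E$, exactly one has $\mathrm{tr}(\Theta\,|\,\pi^J)\ne0$. That trace is $\pm1$.*

*Proof.* The Jacquet–Langlands transfer of $\Pi$ has a one-dimensional space of $J$-invariants, on which $\Theta$ acts by $\pm1$.

Now let $\pi$ be any congruent representation with nonzero trace. It is not a character, since $\bar\rho$ is absolutely irreducible. So it transfers to a cuspidal form $\Pi'$, and $\rho'=\rho_{\Pi'}$ lifts $\bar\rho$. For $v\in Q$, the component $\pi_v$ is trivial, so $\Pi'_v=\mathrm{St}$. We show that $\Pi'_v$ is a twist of $\mathrm{St}$ for each $v\in\Sigma$.

In case (a), the alternative is that $\Pi'_v$ is unramified. If $v\nmid\ell$, this is impossible because $\bar\rho$ is ramified at $v$. If $v\mid\ell$, it contradicts Lemma 10.

In case (b), the alternative is that $\Pi'_v$ is supercuspidal of depth zero. Then $\rho'|_{G_v}$ becomes crystalline over a tame extension, again contradicting Lemma 10.

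In case (c), the alternative is that $\Pi'_v$ is supercuspidal. Then $\rho'(I_v)$ is finite. It is an $\ell$-group, because $\bar\rho(I_v)$ is one. So the parameter of $\Pi'_v$ is induced from a tame character of the unramified quadratic extension, whose restriction to the units is nontrivial of $\ell$-power order.

By the explicit depth zero correspondence [BH, §§34, 54, 56], $\pi_v$ is then two-dimensional and induced from $F_v^\times\mathcal O_{B_v}^\times$. The group $\mathcal O_{B_v}^\times$ acts on it by two nontrivial characters of $(\mathcal O_{B_v}/\mathfrak P_v)^\times$ of $\ell$-power order. If $A_v$ is unramified, then $\mu_v$ maps onto the Sylow $\ell$-subgroup of that group, so $\pi_v^{J_v}=0$. If $A_v$ is ramified, then $J_v$ acts trivially and $\gamma_v$ lies outside the inducing subgroup, so its trace is zero. Both outcomes contradict the choice of $\pi$.

Thus $\Pi'_v=\mathrm{St}\otimes\eta_v$ with $\eta_v^2=1$ for all $v\in\Sigma$. By (G1), $\bar\eta_v$ is a quotient of $V$. Since (6) does not split, $\eta_v=\delta_v$. So $\rho'$ is special at $\Sigma\cup Q$, and Proposition 13 gives $\Pi'=\Pi$. ∎

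The $T_w$ generate a finite $\mathbb Z$-algebra. Let $\mathfrak m$ be its maximal ideal attached to $\bar\rho$. Choose an element $t\equiv1\pmod{\mathfrak m}$ that lies in every other maximal ideal containing $\ell$. All the traces $\mathrm{tr}(\Theta\,|\,\pi^J)$ are algebraic integers, so Lemma 14 gives

$$\mathrm{tr}(t\Theta)\equiv\pm1\pmod\ell.\tag{9}$$

### 4.4. The trace as a sum of class numbers

The operator $t\Theta$ is given by an integer-valued, compactly supported, bi-$J$-invariant function $\varphi$. Suppose that the adelic conjugacy class of $\gamma\in\mathbf G(F)$ meets the support of $\varphi$. By (8) and the definiteness of $B$, the element $\gamma$ generates a CM field $K$ with all the prescribed local behaviour.

Put $\mathbf T=K^\times/F^\times$. Then $\mathbf T(F)$ has index $i_\gamma\in\{1,2\}$ in the centralizer of $\gamma$. Summing the diagonal entries of $t\Theta$ and grouping by conjugacy class gives the finite trace formula

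$$\mathrm{tr}(t\Theta)=\sum_{\{\gamma\}}\frac1{i_\gamma}\ \sum_{y\in\mathbf T(F)\backslash\mathbf G(\mathbb A_f)/J}\frac{\varphi(y^{-1}\gamma y)}{|\mathbf T(F)\cap yJy^{-1}|}.\tag{10}$$

The map $x\mapsto x/\bar x$ embeds each finite subgroup of $\mathbf T(F)$ in the roots of unity of $K$. Since $\zeta_\ell\notin K$, all the denominators in (10) are prime to $\ell$.

The inner summand is constant on orbits of $\mathbf T(\mathbb A_f)$. The size of the orbit of $y$ is the order of the group

$$\mathbf T(\mathbb A_f)/\mathbf T(F)J_y,\qquad J_y=\mathbf T(\mathbb A_f)\cap yJy^{-1}.$$

Let $\mathcal I_K$ and $\mathcal I_F$ be the groups of fractional ideals. The compact group $J_y$ maps into the torsion of $\mathcal I_K/\mathcal I_F$, which is killed by $2$. So the displayed group surjects onto the $\ell$-part of $\mathrm{Cl}_K/\mathrm{im}\,\mathrm{Cl}_F$. The kernel of $\mathrm{Cl}_F\to\mathrm{Cl}_K$ is also killed by $2$, so the order of this $\ell$-part is the $\ell$-part of $h_K/h_F$.

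If $\ell$ divided $h_K/h_F$ for every $K$ occurring in (10), then every orbit would have size divisible by $\ell$. The trace would then be divisible by $\ell$, contradicting (9). This proves Theorem 3. ∎
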